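\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\renewcommand\S{\mathbb S}
\newcommand\e{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[Stable solutions of the Alt-Phillips problem]{Classification of global stable solutions\\ of the Alt-Phillips problem with negative exponents\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\gamma\in(-2,0)$, we prove that the stable solutions in $\R^3$ of the free boundary problem associated with
$$\Delta u=\gamma u^{\gamma-1}$$
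are one-dimensional. We assume neither homogeneity, nor growth bounds, nor regularity of the free boundary.

For homogeneous solutions, stability can be replaced by simple connectedness of the positivity cone. As an application, energy minimizers have smooth free boundaries in dimension three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Alt-Phillips functional \cite{AP}
\begin{equation}\label{energy}
\int\frac{|\nabla u|^2}{2}+u^\gamma\chi_{\{u>0\}},\qquad u\ge0,
\end{equation}
gives the obstacle problem when $\gamma=1$ and the Bernoulli problem \cite{AC} when $\gamma=0$. This paper deals with the range
$$\gamma\in(-2,0),$$
whose variational theory is due to De Silva and Savin \cite{DS1}, and which connects the Bernoulli problem to minimal surfaces. The model solution is
$$c_a(x_n)_+^a,\qquad\text{where}\quad a:=\frac2{2-\gamma}\quad\text{and}\quad c_a:=\frac{2^{a/2}}{a^a}.$$

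Given an open set $U\subseteq\R^n$, we call a nonnegative $u\in C(U)$ a \emph{solution in $U$} if it is of class $C^2$ in $\Omega:=\{u>0\}$ and
\begin{align}
&\Delta u=\gamma u^{\gamma-1}&&\text{in }\Omega,\label{pde}\\
&\lim_{\Omega\ni x\to x_0}\Big(\frac{|\nabla u(x)|^2}2-u^\gamma(x)\Big)=0&&\text{for all }x_0\in U\cap\partial\Omega.\label{fb}
\end{align}
These are the Euler-Lagrange equations of \eqref{energy}, see \cite{CT}. Nothing is required of the set $\partial\Omega$. Writing $\nu:=\nabla u/|\nabla u|$, we call a solution \emph{stable in $U$} if
\begin{equation}\label{stab}
\int_\Omega|\nabla u|^2|D\nu|^2\psi^2\le\int_\Omega|\nabla u|^2|\nabla\psi|^2
\end{equation}
for all bounded, locally Lipschitz $\psi:\Omega\to\R$ vanishing outside a compact subset of $U$. This inequality, of the type introduced in \cite{SZ}, is the second variation condition found by Carducci and Tortone \cite{CT}. They work with smooth $\Omega$ and $u^{1/a}$, and with $\psi\in C^\infty_c(U)$. In that setting the two classes of test functions give the same notion, by density.

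Dipierro, Karakhanyan and Valdinoci \cite{DKV} studied the homogeneous solutions of \eqref{pde} in the plane. In our range of exponents, their Theorem~1.1 says that, up to rotations, the only nontrivial ones are $c_a(x_2)_+^a$ and $c_a|x_2|^a$, provided that $u^{1/a}$ is $C^\xi$ up to the free boundary, away from the origin, for some $\xi>3-2a$. The role of this hypothesis is to make a constant of integration vanish, which amounts to \eqref{fb} away from the origin.

Less is known in higher dimension. The singular set of a minimizer has codimension at least three \cite{DS1}. Global minimizers are one-dimensional if $n\le4$ and $\gamma$ is close to $0$, or if $n\le7$ and $\gamma$ is close to $-2$, by a compactness argument \cite{DS2}. For general $\gamma\in(-2,0)$, stable cones in low dimension have been classified under axial symmetry \cite{CT}.

For $\gamma\in(0,2/3]$, Fern\'andez-Real \cite{FR} proved that classical stable cones in $\R^3$ are flat, while singular minimizing cones exist in $\R^3$ when $\gamma$ is close to $1$ \cite{SY}. For $\gamma=0$, cones were treated in \cite{CJK,JS,OAI}, and entire stable solutions in \cite{CFFS,FRS,LZ}, in dimensions three, four, and up to six respectively.

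Our main result passes from the plane to $\R^3$ and removes homogeneity, in exchange for stability, for all $\gamma\in(-2,0)$.

\begin{theorem}\label{T1}
Let $\gamma\in(-2,0)$ and $n\le3$, and let $u\not\equiv0$ be a stable solution in $\R^n$. Then, up to a rigid motion, one of the following holds:\smallskip

\noindent{\bf[i]} $u(x)=c_a(x_n)_+^a$;\smallskip

\noindent{\bf[ii]} $u(x)=c_a(x_n)_+^a+c_a(-x_n-b)_+^a$ for some $b\ge0$.
\end{theorem}

For homogeneous solutions we allow a singularity at the origin, and we can also do without stability.

\begin{theorem}\label{T2}
Let $\gamma\in(-2,0)$. Let $u\in C(\R^3)$, $u\not\equiv0$, be positively homogeneous of degree $a$ and a solution in $\R^3\setminus\{0\}$. The following are equivalent:\smallskip

\noindent{\bf[i]} up to a rotation, $u(x)=c_a(x_3)_+^a$ or $u(x)=c_a|x_3|^a$;\smallskip

\noindent{\bf[ii]} some connected component of $\{u>0\}\cap\S^2$ is simply connected;\smallskip

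\noindent{\bf[iii]} $u$ is stable in $\R^3\setminus\{0\}$.
\end{theorem}

The implication from [ii] to [i] is the three-dimensional version of the theorem in \cite{DKV}, where the components are arcs and no topological condition appears. In $\R^3$ such a condition is needed: for every $\gamma\in(-2,0)$ there is a homogeneous solution whose positivity set meets $\S^2$ in an annulus.

\begin{corollary}\label{C1}
Let $\gamma\in(-2,0)$ and let $u$ be a local minimizer of \eqref{energy} in an open subset of $\R^n$. If $n=3$, the free boundary of $u$ is a $C^\infty$ surface. If $n\ge4$, it is $C^\infty$ outside a closed set of Hausdorff dimension at most $n-4$.
\end{corollary}

In view of the Bernoulli case, one may expect Theorem~\ref{T1} to hold for $n\le6$. We do not prove this, and our arguments use $n=3$ in an essential way.

Section~\ref{S2} describes the strategy. Sections~\ref{S3} and~\ref{S4} contain pointwise and integral estimates. Homogeneous functions are studied in Section~\ref{S5}, and the map $\nu$ in Section~\ref{S6}. The results above are proved in Section~\ref{S7}, and the annular example is built in Section~\ref{S8}.

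\section{A heuristic outline}\label{S2}

Inequality \eqref{stab} suggests that
$$\int_{B_R}|\nabla u|^2|D\nu|^2\le CR^k,\qquad k:=2a-1\in(0,1).$$
Since this growth is less than linear, the curvature cannot concentrate along curves. Hence, once the blow-downs of $u$ are known to be flat, say horizontal, $\nu$ is uniformly almost vertical on most large spheres, up to the free boundary. Inside such a sphere we can test \eqref{stab} with a truncation of the horizontal part of $\nu$, with no cutoff in space. It follows that the necks which may join the two sides of $\{x_3=0\}$ carry a negligible part of the energy. The remaining part has to grow faster than linearly, unless it is zero.

For cones we use two arguments. If the cross-section is multiply connected, we integrate the Gauss-Bonnet formula over the sublevel sets of $u$ and contradict stability. The topological terms have the right sign because $\gamma<0$. If the cross-section is simply connected, the stress tensor has a potential (an Airy function, as in plane elasticity), whose sign forces flatness.

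Several ideas come from earlier work. The Gauss-Bonnet formula was applied to Bernoulli cones in \cite{CJK}. The gradient bound is of the type of \cite{Mo}, and the monotonicity formula is of the type of \cite{We}, see \cite{DS1} for minimizers. Truncated tilt functions are used for minimal hypersurfaces in \cite{Be}, following \cite{SS}. For the Bernoulli problem, stability is tested with projections of the gradient in \cite{FRS,LZ}, and a compactness statement similar to Lemma~\ref{gap} appears in \cite{LZ}.

\section{Reduction to a degenerate equation}\label{S3}

From now on $n=3$, since a stable solution in lower dimension remains stable when variables are added. Constants may depend on $\gamma$. We set
$$s:=2a-2\in(-1,0),\qquad k:=1+s,\qquad\sigma:=-s=1-k.$$
As in \cite{AP,DKV}, we write $u=c_aw^a$. We also let
\begin{gather*}
q:=|\nabla w|^2,\qquad A:=D^2w,\qquad T:=\Delta w,\qquad Y:=T\nabla w-A\nabla w,\\
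z:=\frac{1-q}{2w},\qquad P:=w^kz=\frac{w^s(1-q)}2,\qquad\rho:=w^sq.
\end{gather*}
Then \eqref{pde} becomes
\begin{equation}\label{eq}
T=-\sigma z\quad\text{in }\Omega,
\end{equation}
and \eqref{fb} says that $P$, extended by zero outside $\Omega$, is continuous. In \eqref{stab} we may replace $|\nabla u|^2$ by $\rho$. We apply the words ``solution'' and ``stable'' to $w$ too, and both notions are preserved by the scaling $w(R\,\cdot)/R$. All integrals are restricted to the positivity set.

The function $w$ is analytic in $\Omega$. Its critical set has measure zero, since $\Delta w\ne0$ there. Direct computations give
\begin{gather}
\nabla P=w^sY,\qquad\dv Y=T^2-|A|^2,\label{PY}\\
q|D\nu|^2=|A|^2-|A\nu|^2,\qquad|Y|^2=q^2\big((\dv\nu)^2+|\partial_\nu\nu|^2\big).\label{Dnu}
\end{gather}
In an orthonormal frame containing $\nu$, the quantity $q|D\nu|^2$ controls all entries of $A$ except $A\nu\cdot\nu$. Thus, by \eqref{eq},
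\begin{equation}\label{Az}
|z|\le C|A|\qquad\text{and}\qquad|A|^2\le C(q|D\nu|^2+z^2).
\end{equation}

\begin{prop}\label{modica}
If $w$ is a solution in $\R^3$, then $\Omega\ne\R^3$ and $q\le1$.
\end{prop}

\begin{proof}
Suppose that $\overline{B_r(x_0)}\subset\Omega$, and let $t$ be the largest number such that $t(r^2-|x-x_0|^2)\le u$. At a contact point, $-6t\le\gamma u^{\gamma-1}\le\gamma(tr^2)^{\gamma-1}$, so that $u(x_0)\ge tr^2\ge cr^a$. Therefore $\Omega\neq\R^3$ and $u\ge cd^a$, where $d$ is the distance to $\R^3\setminus\Omega$.

Next we show that $q\le C$. By scaling, it suffices to do so at the origin when $d(0)=1$. In $B_{3/4}$ we have $|\Delta u|\le Cu$. By the Harnack inequality, $u$ is comparable to $u(0)$ in $B_{1/2}$, and $|\nabla u(0)|\le Cu(0)$. So we only need to bound $u(0)$. Let $\delta:=1-|x|$. Since $u$ is superharmonic, $u\ge cu(0)\delta$ in $B_1$. The function $v:=\delta+\delta^{1+\sigma}+\frac2k\delta^2$ satisfies
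$$v\Delta v+\frac\sigma2(1-|\nabla v|^2)=\frac{\sigma(1-\sigma^2)}2\delta^{2\sigma}+2\delta+O(\delta^{1+\sigma}),$$
hence $c_av^a$ is a subsolution of \eqref{pde} in a fixed annulus $\{0<\delta<\delta_0\}$. The map $t\mapsto\gamma t^{\gamma-1}$ is increasing. If $u(0)$ were large, the comparison principle would thus give $w\ge v$ in this annulus. However, \eqref{fb} gives $q=1+o(w^\sigma)$ near a point of $\partial B_1\cap\partial\Omega$, and then $w\le\delta+o(\delta^{1+\sigma})$ along the radius ending at that point. This proves that $q\le C$.

It follows that $f:=-P\le C_0w^s$. In $\{f>0\}=\{q>1\}$ consider the operator
$$\mathcal L:=\Delta+\frac\sigma{wq}\nabla w\cdot\nabla.$$
From \eqref{PY} and $|A|^2-T^2\ge2T(A\nu\cdot\nu-T)$ we get $\mathcal Lf\ge0$. Moreover, $\mathcal Lw\ge\sigma/w$.

Assume that $m:=f(x_0)>0$. Let $\e:=\sigma/12$ and define $r$ by $C_0(\e r)^s=m/2$. In $G:=B_r(x_0)\cap\{f>m/2\}\Subset\Omega$ we have $w<\e r$, and so
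$$h:=\frac{|x-x_0|^2}{r^2}+3\Big(\e-\frac wr\Big)\quad\text{satisfies}\quad\mathcal Lh\le\frac6{r^2}-\frac\sigma{wr}<0.$$
If $m'$ is the maximum of $f$ in $\overline{B_r(x_0)}$, then $f-m/2\le m'h$ on $\partial G$, hence in $G$. Evaluating at $x_0$ gives $m'\ge2m$. Since $r=Cm^{-1/\sigma}$, iteration produces a convergent sequence of points along which $f\to+\infty$. This contradicts the continuity of $f$.
\end{proof}

In particular $w$ is $1$-Lipschitz, and interior estimates for \eqref{eq} yield
\begin{equation}\label{int}
|D^iw|\le C_iw^{1-i}\quad\text{in }\Omega,\qquad i\ge1.
\end{equation}

\section{Integral estimates and blow-down limits}\label{S4}

We denote by $\zeta_t$ a smooth function with $\zeta_t=0$ in $[0,t]$, $\zeta_t=1$ in $[2t,\infty)$ and $0\le\zeta_t'\le2/t$. We start with an inequality of Hardy type.

\begin{lemma}\label{hardy}
Let $w$ be a solution in $U$ with $q\le1$, and let $z_\e:=w^{-k}(P-\e)_+$ for $\e>0$. For every Lipschitz $\eta\ge0$ with compact support in $U$,
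\begin{equation}\label{H1}
\int w^sz_\e^2\eta\le C\int\rho|D\nu|^2\eta+C\int w^kz_\e^2(\nabla w\cdot\nabla\eta)_+.
\end{equation}
If $w$ is stable, then also
\begin{equation}\label{H2}
\int w^s|A|^2\eta^2\le C\int\rho|\nabla\eta|^2.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{fb}, $z_\e\eta$ has compact support in $\Omega$. By \eqref{eq} and \eqref{PY},
$$\dv(w^kz_\e^2\nabla w)=2w^sz_\e Y\cdot\nabla w-w^sz_\e^2\Big(kq+\frac\sigma2(1-q)\Big).$$
The last bracket is at least $\min\{k,\sigma/2\}$, and $w^s|Y|^2\le C\rho|D\nu|^2$. Integrating against $\eta$ and using Young's inequality, we get \eqref{H1}.

In the stable case, we apply \eqref{H1} to $\eta^2$ and use $2wz_\e\le1$ to obtain $\int w^sz_\e^2\eta^2\le C\int\rho|\nabla\eta|^2$. Letting $\e\to0$, we deduce \eqref{H2} from \eqref{Az} and \eqref{stab}.
\end{proof}

\begin{lemma}
If $w$ is a stable solution in $\R^3$, then, for every ball $B$ of radius $R$ and every $t>0$,
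\begin{equation}\label{growth}
\int_Bw^s\le CR^{2+k},\qquad\int_Bw^s|A|^2\le CR^k,\qquad\int_{B\cap\{w<t\}}w^s\le Ct^kR^2.
\end{equation}
\end{lemma}

\begin{proof}
We may take $B=B_1$. Let $\eta$ be a cutoff between $B_1$ and $B_2$. We test \eqref{eq} with $(\min\{w,t\}^k-\e^k)_+\eta^2$ and let $\e\to0$. Since $w^s=w^sq+2w^kz$, we find
\begin{equation}\label{vol}
\int_{\{w<t\}}w^s\eta^2\le C\int\min\{w,t\}^k\big(z\eta^2+\eta|\nabla\eta|\big).
\end{equation}
The right-hand side is finite, as $P$ is locally bounded.

If $w(0)\ge3$, the first estimate is obvious. Otherwise $w<5$ in $B_2$. Then \eqref{vol} with $t=5$, and \eqref{H2} for $\eta^2$, give
$$\int w^s\eta^2\le C+C\Big(\int w^sz^2\eta^4\Big)^{1/2}\le C+C\Big(\int w^s\eta^2\Big)^{1/2}.$$
This proves the first estimate, and the second follows from \eqref{H2}. Finally, $z\le1+w^sz^2$, so $\int_{B_2}z\le C$, and the third estimate follows from \eqref{vol}.
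\end{proof}

\begin{lemma}\label{blow}
Let $w$ be a stable solution in $\R^3$ with $w(0)=0$, and let $R_j\to\infty$. A subsequence of $w_j:=w(R_j\,\cdot)/R_j$ converges locally uniformly to some $w_\infty$, and smoothly on compact subsets of $\{w_\infty>0\}$. The limit is homogeneous of degree one. It satisfies \eqref{eq}, $q\le1$, the bounds \eqref{growth}, and the stability inequality for all $\psi\in C_c^\infty(\R^3)$.
\end{lemma}

\begin{proof}
The convergence follows from Proposition~\ref{modica} and \eqref{int}. Fatou's lemma applies to \eqref{growth} and to the left-hand side of \eqref{stab}. The right-hand side of \eqref{stab} converges, by the third bound in \eqref{growth}.

To prove homogeneity, let $V:=w^s\big((1+q)x-2(x\cdot\nabla w-w)\nabla w\big)$. In $\Omega$,
$$\dv V=(3+s)w^s(1+q)\qquad\text{and}\qquad|V\cdot\nabla w|\le2w^k(|x|z+1).$$
Hence $|V\cdot\nabla\zeta_t(w)|\le Cw^s(|x|z+1)\chi_{\{0<w<2t\}}$, which tends to zero in $L^1_{\rm loc}$. So the formula for $\dv V$ holds in $\R^3$ in the sense of distributions, with $V$ and its divergence extended by zero. It follows that
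$$W(r):=r^{-3-s}\int_{B_r}w^s(1+q)-\frac{2r^{-4-s}}{2+s}\int_{\partial B_r}w^{2+s}$$
satisfies
$$W'(r)=2r^{-5-s}\int_{\partial B_r}w^s(x\cdot\nabla w-w)^2.$$
By \eqref{growth}, $W$ is bounded. Thus the scale invariant integral $\int|x|^{-5-s}w^s(x\cdot\nabla w-w)^2$ is finite, and $x\cdot\nabla w_\infty=w_\infty$ in $\{w_\infty>0\}$. As $w_\infty$ is continuous, it is homogeneous.
\end{proof}

\section{Methods on the sphere}\label{S5}

In this section $w\not\equiv0$ is continuous, nonnegative and homogeneous of degree one, and it satisfies \eqref{eq}. Condition \eqref{fb} is not assumed unless stated.

Let $y$ be the restriction of $w$ to $(\S^2,g)$. Derivatives and integrals are now taken on $\S^2$. With $p:=|\nabla y|^2$, we have
$$q=p+y^2,\qquad A=\nabla^2y+yg,\qquad T=\Delta y+2y=-\sigma z.$$
Here $Y$ stands for the tangential field $T\nabla y-A\nabla y$. Since $\dv A=\nabla T$,
\begin{equation}\label{PYS}
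\nabla P=y^sY\qquad\text{and}\qquad\dv Y=2\det A-yT.
\end{equation}
We will use the following weak substitute for the free boundary condition:
\begin{equation}\label{weak}
z\ge0,\qquad\int(y^s+z)<\infty,\qquad\e_t:=t^k\int_{\{y=t\}}(1+z)\to0,
\end{equation}
where the limit is along some sequence of regular values $t\searrow0$. Note that $z\ge0$ gives $y\le1$ and $\Delta y<0$ in $\{y>0\}$. In particular $y$ has no positive local minima.

\begin{lemma}\label{weakL}
If $w$ is a solution in $\R^3\setminus\{0\}$, then \eqref{weak} holds.
\end{lemma}

\begin{proof}
Suppose that $P$ has a negative minimum on $\S^2$. At that point $T>0$ and, by \eqref{PYS}, $Y=0$ and $2\det A\ge yT$. So $A$ and $Tg-A$ are positive definite, and $Y=0$ gives $\nabla y=0$. Then $T=\sigma(y^2-1)/(2y)<y$, whereas $T^2\ge4\det A\ge2yT$. This contradiction shows that $z\ge0$.

By \eqref{fb}, $P\to0$ and $p\to1$ uniformly as $y\to0$. Therefore, for small $t$, the function
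$$L(t):=\int_{\{y=t\}}|\nabla y|=\int_{\{y>t\}}(2y+\sigma z)$$
satisfies $-L'\le Ct^{-k}L$. As $k<1$, $L$ is bounded. Thus $z$ is integrable and the level sets have bounded length for small $t$. The rest follows from the coarea formula and from $P\to0$.
\end{proof}

We recall that, if $0<L\le\pi/2$, $m\ge0$ is nonincreasing in $(0,L)$ and $h(0)=0$, then
\begin{equation}\label{wirt}
\int_0^Lm\,h^2\le\int_0^Lm\,(h')^2.
\end{equation}
For $m=\chi_{(0,L')}$ this is Wirtinger's inequality, and the general case follows by superposition.

Given a component $\Sigma$ of $\{y>0\}$, we fix a point of $\Sigma$ and call $\Sigma_t$ the component of $\{y>t\}$ containing it. These sets exhaust $\Sigma$ as $t\searrow0$.

\begin{prop}\label{disc}
Assume \eqref{weak}, and that a component $\Sigma$ of $\{y>0\}$ is simply connected. Then, up to a rotation, $w=(x_3)_+$ or $w=|x_3|$.
\end{prop}

\begin{proof}
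Consider the symmetric tensor
$$N:=y^s\Big(\nabla y\otimes\nabla y+\Big(yz-\frac{y^2}{2+s}\Big)g\Big),\qquad\tr N=y^s-\frac{4+s}{2+s}y^{2+s}.$$
By \eqref{PYS},
\begin{equation}\label{cod}
\dv N=y^s\Big(\frac{sp}y+2T-4y\Big)\nabla y=\nabla\tr N.
\end{equation}
If $\tau$ is a unit tangent vector to $\{y=t\}$, then
\begin{equation}\label{trac}
|N\tau|\le t^k(1+z).
\end{equation}
In two dimensions, \eqref{cod} is the Codazzi equation. Together with the symmetry of $N$, it says that $N$ is closed as an $\R^3$-valued one-form. Hence $N=d\Phi$ for some $\Phi:\Sigma\to\R^3$, and $\varphi:=\Phi\cdot x$ satisfies
$$\nabla^2\varphi+\varphi g=N.$$

The set $\Sigma$ contains no closed hemisphere. Otherwise, integrating $\Delta y+2y\le0$ over it against the height function, we would find that $y$ has nonpositive integral on the equator.

Let $t$ be as in \eqref{weak}. Every component of $\S^2\setminus\overline{\Sigma_t}$ meets the connected set $\S^2\setminus\Sigma$, because $y$ has no local minimum in $\Sigma$. So $\partial\Sigma_t$ is a single curve. By \eqref{trac}, after adding to $\Phi$ a constant depending on $t$, we have $|\Phi|\le\e_t$ on $\partial\Sigma_t$. We claim that
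\begin{equation}\label{airy}
\varphi\ge-\e_t-2t^{2a}\quad\text{in }\Sigma_t.
\end{equation}
Indeed, take a shortest geodesic from $\partial\Sigma_t$ to a given point of $\Sigma_t$, with arclength $\theta\in[0,L]$. We know that $L<\pi/2$. Along it, with $h:=y^a-t^a$,
$$\varphi''+\varphi\ge y^s(y')^2-\frac{y^{2a}}{2a}\ge\frac{(h')^2-ah^2}{a^2}-2t^{2a}.$$
We multiply by $\sin(L-\theta)$, integrate, and use \eqref{wirt} and $a<1$. This gives
$$\varphi(L)\ge\varphi(0)\cos L+\varphi'(0)\sin L-2t^{2a},$$
and \eqref{airy} follows.

By Green's formula, \eqref{airy} and $\int_{\partial\Sigma_t}|\nabla y|=\int_{\Sigma_t}(2y+\sigma z)$,
$$\int_{\Sigma_t}(y-t)\tr N=-\int_{\Sigma_t}\varphi\,(\sigma z+2t)+\int_{\partial\Sigma_t}\varphi|\nabla y|\le C(\e_t+t^{2a})\int_\Sigma(1+z).$$
Thus $\int_\Sigma y\tr N\le0$. On the other hand,
$$\dv(y^{k+1}\nabla y)=(k+1)\,y\tr N-(k+3)\,y^{k+1}z,$$
and the integral of the left-hand side over $\Sigma_t$ is $O(\e_t)$. We conclude that $z=0$ in $\Sigma$. In the cone over $\Sigma$, $w$ is then harmonic with $|\nabla w|=1$, hence linear. Since $y=0$ on $\partial\Sigma$, after a rotation $\Sigma=\{x_3>0\}$ and $y=x_3$ there.

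Any other component $\Sigma'$ lies in $\{x_3<0\}$. With $f:=y^{k+1}/(k(k+1))$, we have
$$\dv\big((g\tr N-N)\nabla x_3\big)=-x_3\tr N,\qquad\Delta f+2f=\tr N-\frac{k+1}kP.$$
We integrate over $\Sigma'_t$ the first identity, and the second one multiplied by $x_3$. All boundary terms are $O(\e_t)$, see \eqref{trac}. Hence $\int_{\Sigma'}x_3P=0$, and $z=0$ in $\Sigma'$. As before, $\Sigma'=\{x_3<0\}$ and $y=-x_3$ there.
\end{proof}

\begin{prop}\label{cone}
Assume that $z\ge0$, that $\int y^s(1+|A|^2)<\infty$, and that the stability inequality holds for radial $\psi\in C_c^\infty(\R^3\setminus\{0\})$. Then, up to a rotation, $w=(x_3)_+$ or $w=|x_3|$.
\end{prop}

\begin{proof}
By the coarea formula, $\int_0^1\e_t\,dt/t<\infty$, so \eqref{weak} holds. By Proposition~\ref{disc}, it suffices to find a simply connected component.

Where $\nabla y\neq0$, let $e:=\nabla y/|\nabla y|$, complete it to an orthonormal frame $(e,\tau)$, and set $\lambda:=A\tau\cdot\tau$ and $\beta:=A\tau\cdot e$. Since $\tau\perp\nu$, \eqref{Dnu} gives $\lambda^2+\beta^2\le q|D\nu|^2$. The infimum of $\int_0^\infty r^{2+s}(\psi')^2\big/\int_0^\infty r^s\psi^2$ is the Hardy constant $k^2/4$. Stability thus yields $\int y^s(\lambda^2+\beta^2)\le\frac{k^2}4\int y^s$. In particular, for some component $\Sigma$,
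\begin{equation}\label{JI}
J:=\int_\Sigma y^s(\lambda^2+\beta^2)\le\frac{k^2}4I,\qquad\text{where }I:=\int_\Sigma y^s.
\end{equation}

Suppose that $\Sigma$ is not simply connected. Then neither is $\Sigma_t$, for small regular values $t$. For a regular value $l>t$, let $G_l:=\Sigma_t\cap\{y<l\}$. Each component of $G_l$ has a boundary curve in $\partial\Sigma_t$, since $y$ has no local minima. If this were its only boundary curve, the component would be a disc and would coincide with $\Sigma_t$. Therefore $G_l$ has nonpositive Euler characteristic. Since $\dv e=(\lambda-y)/|\nabla y|$, the Gauss-Bonnet formula gives
$$|G_l|+\kappa(l)-\kappa(t)\le0,\qquad\text{where }\kappa(l):=\int_{\overline{\Sigma_t}\cap\{y=l\}}\frac{\lambda-y}{|\nabla y|}.$$
This includes the values $l>\max y$, for which $\kappa(l)=0$. We multiply by $\sigma l^{s-1}>0$ and integrate over $(t,\infty)$. As the critical set of $y$ is negligible, the coarea formula gives
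\begin{equation}\label{GB}
k\int_{\Sigma_t}y^s\le t^s\kappa(t)+s\int_{\Sigma_t}y^{s-1}\lambda.
\end{equation}
Next, $Y\cdot\nabla y=p\lambda$. Integrating $\dv(y^sY)$ and using \eqref{PYS}, we get
$$0=t^s\int_{\partial\Sigma_t}\lambda|\nabla y|+\int_{\Sigma_t}\Big(sy^{s-1}p\lambda+y^s(2\det A-yT)\Big).$$
We subtract this from \eqref{GB}. Since $1-p=y(y+2z)$, $sz=T$ and $\det A=(T-\lambda)\lambda-\beta^2$, the terms in $T\lambda$ cancel and we obtain
$$k\int_{\Sigma_t}y^s\le t^k\int_{\{y=t\}}\frac{(1+2z)|\lambda|}{|\nabla y|}+\int_{\Sigma_t}y^s\big(2\lambda^2+2\beta^2+sy\lambda+yT\big).$$
The first term on the right is integrable with respect to $dt/t$, by the coarea formula and \eqref{Az}. So it tends to zero along a sequence of regular values $t\searrow0$. Using $T\le0$, $y\le1$ and \eqref{JI}, we arrive at
$$kI\le2J+\sigma\sqrt{IJ}\le\Big(\frac{k^2}2+\frac{\sigma k}2\Big)I=\frac k2I,$$
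which is impossible.
\end{proof}

\section{Behavior of the unit normal}\label{S6}

In this section $w$ is a stable solution in $\R^3$. Let $\mathcal T$ be the class of bounded functions $\varphi$ with bounded support which are locally Lipschitz in $\Omega\cap\{\nabla w\ne0\}$ and satisfy $\int\rho|\nabla\varphi|^2<\infty$. We first show that $\nu$ is a weighted harmonic map up to the free boundary.

\begin{lemma}\label{harm}
Inequality \eqref{stab} holds for all $\psi\in\mathcal T$. Moreover,
\begin{equation}\label{HM}
\int\rho\,D\nu:D\Phi=\int\rho|D\nu|^2\,\nu\cdot\Phi\qquad\text{for all }\Phi\in\mathcal T^3.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{growth}, as $t\to0$,
$$\int_{B_R}\rho\,\big|\nabla\zeta_t(|\nabla w|)\big|^2\le C\int_{B_R\cap\{0<|\nabla w|<2t\}}w^s|A|^2\to0.$$
So each $\varphi\in\mathcal T$ is approximated in energy by the functions $\varphi\,\zeta_t(|\nabla w|)$, which are locally Lipschitz in $\Omega$. This proves the first claim.

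Differentiating \eqref{eq} gives $\dv(w^s\nabla\partial_iw)=-w^{s-1}T\partial_iw$. Hence
$$J_{il}:=w^s(\partial_iw\nabla\partial_lw-\partial_lw\nabla\partial_iw)=\rho(\nu_i\nabla\nu_l-\nu_l\nabla\nu_i)$$
is divergence free in $\Omega$. By \eqref{PY}, $J_{il}\cdot\nabla w=\partial_lw\,\partial_iP-\partial_iw\,\partial_lP$. If $\varphi\in\mathcal T$ is locally Lipschitz in $\Omega$ and $\zeta:=\zeta_t(w)$, two integrations by parts give
$$\int\zeta\,J_{il}\cdot\nabla\varphi=-\int\varphi\,(\partial_l\zeta\,\partial_iP-\partial_i\zeta\,\partial_lP)=\int P\,(\partial_l\zeta\,\partial_i\varphi-\partial_i\zeta\,\partial_l\varphi).$$
The last integral is bounded by $C\int_{\{w<2t\}}w^sz\sqrt q\,|\nabla\varphi|$, which tends to zero by \eqref{growth}. Thus $\int J_{il}\cdot\nabla\varphi=0$, and this extends to all $\varphi\in\mathcal T$. Choosing $\varphi=\nu_i\Phi_l$ and summing over $i,l$, we get \eqref{HM}.
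\end{proof}

Write $\nabla'w:=(\partial_1w,\partial_2w)$ and $\nu=(\vartheta\omega,\nu_3)$, with $\vartheta\ge0$ and $\omega\in\S^1$. Where $\vartheta>0$, let $\Gamma:=\vartheta^2|D\omega|^2$. We have
\begin{equation}\label{alg}
|D\nu|^2\le4\Gamma+2q^{-2}|Y|^2.
\end{equation}
To see this, use the frame $\nu$, $b:=(\omega^\perp,0)$, $c:=\nu\times b$. Then $\Gamma=\sum_i(\partial_i\nu\cdot b)^2$. The other entries of $D\nu$ which may be nonzero are $\partial_b\nu\cdot c=\partial_c\nu\cdot b$, $\partial_c\nu\cdot c=\dv\nu-\partial_b\nu\cdot b$ and $\partial_\nu\nu\cdot c$. So \eqref{alg} follows from \eqref{Dnu}.

\begin{lemma}\label{tilt}
If $\nabla w\neq0$ and $\vartheta<\e$ on $\Omega\cap\partial B_r$, then
$$\int_{B_r\cap\{\vartheta>2\e\}}\rho\,\Gamma\le2\e\int_{B_r}\rho|D\nu|^2.$$
\end{lemma}

\begin{proof}
The function $f:=(\vartheta-\e)_+\chi_{B_r}$ belongs to $\mathcal T$. From \eqref{HM} with $\Phi=(f\omega,0)$,
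$$\int\rho\Big(|\nabla f|^2+\frac f\vartheta\Gamma\Big)=\int\rho|D\nu|^2(f^2+\e f).$$
We conclude by applying \eqref{stab} to $f$.
\end{proof}

The next lemma shows that $\Gamma$ detects the points where $q$ is not close to $1$.

\begin{lemma}\label{gap}
For each $\delta>0$ there is $M\ge1$, depending only on $\delta$ and $\gamma$, such that, if $x\in\Omega$ and $q(x)\le1-\delta$, then
$$w^k(x)\le M\int_{G(x)}\rho\,\Gamma,\qquad G(x):=B_{Mw(x)}(x)\cap\Big\{w>\frac{w(x)}M,\ \vartheta>\frac1M\Big\}.$$
\end{lemma}

\begin{proof}
Otherwise, after translations and dilations, for each integer $M$ there is a stable solution for which the claim fails at $x=0$, with $w(0)=1$. A subsequence converges to a $1$-Lipschitz function, still called $w$, smoothly on compact subsets of its positivity set. The limit satisfies \eqref{eq}, \eqref{growth} and $z(0)>0$. Moreover, $D\omega=0$ wherever $w>0$ and $\nabla'w\ne0$.

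Let $\Omega_0$ be the component of $\{w>0\}$ containing $0$. Either $\nabla'w\equiv0$ in $\Omega_0$, or $\omega$ is constant in an open subset of $\Omega_0$. In both cases, by analyticity, $\partial_ew\equiv0$ in $\Omega_0$ for some unit vector $e$. Then $\Omega_0$ and the restriction of $w$ to it are invariant under translations along $e$. Hence $\int_{B_R}w^sz^2\ge cR$ for large $R$. This contradicts \eqref{growth}, because $k<1$.
\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T2} and of Corollary~\ref{C1}}\label{S7}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Proposition~\ref{modica}, we may assume that $w(0)=0$. Let
$$E(R):=\int_{B_R}\rho|D\nu|^2.$$
It suffices to prove that $E\equiv0$. Indeed, in that case $Y=0$, so $P$ is locally constant in $\Omega$, and it vanishes by \eqref{fb}. Thus $q=1$ and $\Delta w=0$, whence $A=0$. Each component of $\Omega$ is then a halfspace, in which $w$ is the distance to the boundary, and this gives [i] or [ii].

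Suppose that $E\not\equiv0$. By \eqref{growth}, $E(R)/R\to0$ as $R\to\infty$. So $E(R)/R$ attains its maximum over $[j,\infty)$ at some $R_j$. The energy $E_j$ of $w_j:=w(R_j\,\cdot)/R_j$ satisfies
\begin{equation}\label{doub}
E_j(r)\le r\mu_j\quad\text{for all }r\ge1,\qquad\text{where }\mu_j:=E_j(1)>0.
\end{equation}
By Lemma~\ref{blow} and Proposition~\ref{cone}, up to a subsequence and a rotation, $w_j$ converges to $0$, $(x_3)_+$ or $|x_3|$. From now on $w$, $q$, $\nu$, and so on refer to $w_j$, and $o(\cdot)$ refers to $j\to\infty$ with all other parameters fixed.

\medskip\noindent\emph{Step 1: good spheres.}
We call $r$ \emph{$\e$-good} if at each point of $\Omega\cap\partial B_r$, for one choice of the sign,
\begin{equation}\label{good}
|\nabla w\mp e_3|+|w\mp x_3|<\e.
\end{equation}
We claim that, given $\e\in(0,1/2)$ and $K>1$, all $r\in(1,K)$ outside a set of measure $o(1)$ are $\e$-good.

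Fix $L>0$. By \eqref{growth} and the one-dimensional maximal inequality, all $r\in(1,K)$ outside a set of measure $C_K/L$ satisfy
\begin{equation}\label{max}
\int_{\{||x|-r|<t\}}w^s|A|^2\le Lt\qquad\text{for all }t\in(0,1).
\end{equation}
Take such an $r$, and a point $x\in\Omega$ with $t:=w(x)<1/3$ and $||x|-r|\le2t$. Let $b:=t|A(x)|$. By \eqref{int}, $|A|\ge b/(2t)$ in a ball $B_{cbt}(x)\subseteq B_{t/2}(x)$. So \eqref{max} gives $b^5t^{1+s}\le CLt$. By \eqref{Az}, at all such points,
\begin{equation}\label{hol}
1-q\le Cw|A|\le C_Lw^{\sigma/5}.
\end{equation}

Let $t_0$ be small, depending on $L$ and $\e$. From a point $x\in\partial B_r$ with $0<w(x)<t_0$, follow the integral curve of $\nu$. As long as $|\nabla w|\ge1/2$, the length travelled is less than $2w$. So \eqref{hol} applies, and it gives $|\nabla w|\ge3/4$ while $w\le t_0$. The curve therefore reaches a point $\bar x$ with
$$w(\bar x)=t_0,\qquad|\bar x-x|\le2t_0,\qquad|\nabla w(\bar x)-\nabla w(x)|\le C_Lt_0^{\sigma/5}.$$
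For large $j$, by smooth convergence, \eqref{good} holds with $\e/2$ in the (possibly empty) set $B_{K+1}\cap\{w\ge t_0\}$. Hence $r$ is $\e$-good. As $L$ is arbitrary, the claim follows.

\medskip\noindent\emph{Step 2: the set where $q$ is not close to $1$.}
On an $\e$-good sphere we have $\vartheta<\e$. We apply Lemma~\ref{tilt} with an $\e$-good radius in $(K,K+1)$ and use \eqref{doub}. Since $\e$ is arbitrary,
\begin{equation}\label{o1}
\int_{B_K\cap\{\vartheta>\ell\}}\rho\,\Gamma=o(\mu_j)\qquad\text{for all }K>1,\ \ell>0.
\end{equation}

Given $\delta>0$, let $Z:=B_K\cap\Omega\cap\{q\le1-\delta\}$, and let $M$ and $G(x)$ be as in Lemma~\ref{gap}. By smooth convergence, $w=o(1)$ uniformly in $Z$. So $G(x)\subset B_{K+1}$ for $x\in Z$ and $j$ large. If $\xi\in G(x)$, then $|x-\xi|\le M^2w(\xi)$ and $w(x)\ge w(\xi)/(M+1)$. Consequently, for each $\xi$,
$$\int_{\{x:\ \xi\in G(x)\}}w^{-3}(x)\,dx\le C_M.$$
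We multiply the inequality of Lemma~\ref{gap} by $w^{-3}(x)$ and integrate over $Z$. Fubini's theorem and \eqref{o1} give
\begin{equation}\label{o2}
\int_{B_K\cap\{q\le1-\delta\}}w^{s-2}=o(\mu_j)\qquad\text{for all }K>1,\ \delta>0.
\end{equation}

\medskip\noindent\emph{Step 3: the set where $\nu$ is not almost vertical.}
We show that
\begin{equation}\label{o3}
\int_{B_2\cap\{\vartheta>\ell\}}\rho|D\nu|^2=o(\mu_j)\qquad\text{for all }\ell\in(0,1).
\end{equation}
First, use \eqref{H1} with $\eta:=\min\{1,(10-|x|-2w)_+\}$. This function equals $1$ in $B_3$, since $w\le|x|$. Also, $\nabla w\cdot\nabla\eta\le0$ where $q\ge1/4$, and $w^kz^2\le Cw^{s-2}$ in $B_{10}$. Letting the parameter in \eqref{H1} tend to zero, we infer from \eqref{Az}, \eqref{doub} and \eqref{o2} that, for large $j$,
\begin{equation}\label{hess}
\int_{B_3}w^s|A|^2\le C\mu_j.
\end{equation}

Now take an $(\ell/4)$-good radius $r\in(2,3)$, and let $h:=\zeta_{\ell/4}(|\nabla'w|)\chi_{B_r}$. This function is smooth in $\Omega$, with $|\nabla h|\le C_\ell|A|$. We integrate the divergence of $\zeta_t(w)hPY$ and let $t\to0$. The term with $\nabla\zeta_t(w)$ is bounded by $C\int_{B_3\cap\{w<2t\}}w^s|A|^2$, so it disappears. By \eqref{PY},
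$$\int h\,w^s|Y|^2=-\int P\,(h\dv Y+Y\cdot\nabla h)\le C_\ell\int_{B_3}w^s(1-q)|A|^2.$$
We split the last integral according to whether $q>1-\delta$ or not. By \eqref{hess}, \eqref{int} and \eqref{o2}, it is at most $C\delta\mu_j+o(\mu_j)$ for each $\delta>0$. Hence it is $o(\mu_j)$.

In $B_2\cap\{\vartheta>\ell,\ q\ge1/4\}$ we have $h=1$. So this set contributes $o(\mu_j)$ to \eqref{o3}, by \eqref{alg} and \eqref{o1}. In $\{q<1/4\}$ we use $\rho|D\nu|^2\le Cw^{s-2}$ and \eqref{o2}. This proves \eqref{o3}.

\medskip\noindent\emph{Step 4: a Poincar\'e inequality.}
Let $\e$ be small, and let $r\in(1,2)$ be $\e$-good, with $E_j'(r)=\int_{\partial B_r}\rho|D\nu|^2<\infty$. The sign in \eqref{good} splits $\Omega\cap\partial B_r$ into disjoint, relatively open sets $S_+$ and $S_-$. We claim that there are vectors $c_\pm$, with $|c_\pm\mp e_3|\le C\e$, such that
\begin{equation}\label{poin}
\int_{S_\pm}\rho|\nu-c_\pm|^2\le(1+C\e)\,r^2\int_{S_\pm}\rho|D_{\rm tan}\nu|^2,
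\end{equation}
where $D_{\rm tan}$ is the derivative along $\partial B_r$.

By symmetry it is enough to consider $S_+$, which we may assume nonempty. Let
$$\Theta(x):=r\,\frac{(x_1,x_2,w(x))}{|(x_1,x_2,w(x))|},\qquad\Theta:S_+\to H:=\partial B_r\cap\{x_3>0\}.$$
By \eqref{good}, $d\Theta$ changes lengths by a factor $1+O(\e)$, and $\Theta_3=(1+O(\e))w$. So $\Theta$ is a proper local diffeomorphism, hence a covering. The pole has only one preimage, thus $\Theta$ is a diffeomorphism.

Since $q=1+O(\e)$ on $S_+$, it remains to show, for $f:=\nu\circ\Theta^{-1}$, that
$$\int_Hx_3^s|f-c_+|^2\le r^2\int_Hx_3^s|D_{\rm tan}f|^2.$$
Let $\bar f(\phi)$ be the mean of $f$ on the parallel of latitude $\phi$, and let $c_+:=\bar f(0^+)$. This limit exists, because $s<0$ and the right-hand side is finite. The functions $f-\bar f$ and $\bar f-c_+$ are orthogonal on each parallel. The first is controlled by the derivative along the parallels, by Wirtinger's inequality on circles. The second is controlled by the derivative along the meridians, by \eqref{wirt} with the decreasing weight $\sin^s\phi\cos\phi$. Both constants are at most $r^2$, and \eqref{poin} follows.

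\medskip\noindent\emph{Step 5: conclusion.}
Fix a smooth $\alpha:\R\to[0,1]$, equal to $0$ in $(-\infty,-1/2]$ and to $1$ in $[1/2,\infty)$. Set $c:=\alpha(\nu_3)c_++(1-\alpha(\nu_3))c_-$. We use \eqref{HM} with $\Phi$ equal to $c$ times a radial cutoff, and recall that $\nu\cdot\partial_r\nu=0$. For almost every $r$, this gives
$$\int_{B_r}\rho\big(|D\nu|^2\,\nu\cdot c-D\nu:Dc\big)=\int_{\partial B_r}\rho\,(\nu-c)\cdot\partial_r\nu.$$
By linearity, the exceptional set of radii can be taken independent of $c_\pm$. So we may choose $r$ and $c_\pm$ as in Step~4.

Where $\vartheta\le\e$ we have $Dc=0$ and $\nu\cdot c\ge1-C\e$. Elsewhere, the integrand on the left is bounded by $C\rho|D\nu|^2$. By \eqref{o3}, the left-hand side is then at least $(1-C\e)\mu_j-o(\mu_j)$, uniformly in $r$. By \eqref{poin}, the right-hand side is at most
$$(1+C\e)\,r\Big(\int_{\partial B_r}\rho|D_{\rm tan}\nu|^2\Big)^{1/2}\Big(\int_{\partial B_r}\rho|\partial_r\nu|^2\Big)^{1/2}\le\frac{1+C\e}2\,rE_j'(r).$$
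Thus $rE_j'(r)\ge(2-C\e-o(1))\mu_j$ for all $r\in(1,2)$ outside a set of measure $o(1)$. Integrating and using \eqref{doub},
$$\mu_j\ge E_j(2)-E_j(1)\ge\big(2\log2-C\e-o(1)\big)\mu_j.$$
Since $2\log2>1$, this is false for small $\e$ and large $j$. Hence $E\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Clearly [i] implies [ii] and [iii]. By Lemma~\ref{weakL}, \eqref{weak} holds, so [ii] implies [i] by Proposition~\ref{disc}. If [iii] holds, then \eqref{weak} and \eqref{H2}, with $\eta$ supported in an annulus, give $\int y^s(1+|A|^2)<\infty$. Then [i] follows from Proposition~\ref{cone}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
The functional in \cite{DS1,CT} differs from \eqref{energy} only by a normalization. By \cite{DS1}, the free boundary is $C^{1,\alpha}$ outside a closed singular set, which is empty for $n<n^*$ and has dimension at most $n-n^*$ otherwise. Here $n^*\ge3$ is the least dimension admitting a singular minimizing cone. By \cite[Theorem~1.1]{CT}, near regular points $\Omega$ is a smooth domain and $w$ is smooth in $\overline\Omega$. Since $|\nabla w|=1$ on the regular part of $\partial\Omega$, \eqref{fb} holds there.

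As $n^*\ge3$, a minimizing cone in $\R^3$ is regular away from the origin. It is stable there by \cite[Theorem~1.3]{CT}, so Theorem~\ref{T2} applies. The function $c_a|x_3|^a$ is excluded, since its positivity set lies on both sides of the free boundary. Therefore $n^*\ge4$.
\end{proof}

\section{A comment about non-flat cones}\label{S8}

We check that, for each $\gamma\in(-2,0)$, some homogeneous solution in $\R^3\setminus\{0\}$ violates the conditions of Theorem~\ref{T2}. It is the counterpart of the cone found in \cite{AC} for $\gamma=0$.

Let $y$ be an even function of the latitude $\phi$, with $y(0)=b\in(0,1]$. In terms of $h:=y^a$, equation \eqref{eq} reads
$$(h'\cos\phi)'=-\big(a(a+1)h+a(1-a)h^{1-2/a}\big)\cos\phi,\qquad h'(0)=0.$$
For $\phi>0$ the solution decreases, with $h'\le-a(1-a)b^{a-2}\tan\phi$. So it reaches zero at some $\phi_b<\pi/2$, and $\phi_b\le Cb$. Taking $y$ as the independent variable, we get from \eqref{PYS} that
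$$\frac{d\phi}{dy}=-\frac1{\sqrt p},\qquad\frac{dP}{dy}=y^s\big(y+\sqrt p\,\tan\phi\big),\qquad p=1-y^2-2y^\sigma P.$$
The second right-hand side grows at most linearly in $P$. Near $y=0$, the system is locally Lipschitz in $(\phi,P)$, with a constant which is integrable in $y$. Hence $P$ has a finite limit $P_b$ as $y\searrow0$, and $P_b$ is continuous in $b$.

At the equator, $P=b^s(1-b^2)/2$. Since $dP/dy>0$, we have $P_1<0$. For small $b$, we have $dP/dy\le2y^s$ as long as $P\ge0$, and so $P_b\ge b^s(1-b^2)/2-2b^k/k>0$. Thus $P_b=0$ for some $b\in(0,1)$. The corresponding function $u$, extended by zero, solves \eqref{pde} and \eqref{fb} in $\R^3\setminus\{0\}$, and its positivity set is the cone $\{|\phi|<\phi_b\}$.

\end{document}
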